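\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ho}{\mathsf H}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\AAA}{\mathcal A}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\SSS}{\mathcal S}
\newcommand{\sfa}{\mathsf a}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\negl}{O(\Lambda^{-\infty})}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Cascades from Schwartz data in a harmonic trap]{Infinite cascades from Schwartz data for the nonlinear Schr\"odinger equation with harmonic trapping}
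\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the cubic Schr\"odinger equation on $\R^3$ with a cigar-shaped harmonic trap which start arbitrarily close to zero in the Schwartz space, and whose $H^s$ norms tend to infinity for every $s>3$. At all large times these norms lie between two powers of $\log t$. This answers a question of Hani and Thomann. The main step concerns the continuous resonant (CR) equation: data which tend to zero in \emph{every} Sobolev norm can become arbitrarily large in a \emph{fixed} one, in polynomial time. We obtain the same conclusion for the cubic equation on $\R^2$ with full trapping. The mechanism is a Fermi acceleration, in which a weak wave is caught between eight Gaussians that never meet.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the transfer of energy to small scales for the equation
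\begin{equation}\label{NLS}
i\partial_tU=(-\partial_x^2-\Delta_y+|y|^2)U+\kappa|U|^2U,\qquad (x,y)\in\R\times\R^2,\quad \kappa=\pm1 .
\end{equation}
Hani and Thomann \cite{HT} proved that its small, smooth and localized solutions are governed for large times by the (CR) equation of Faou, Germain and Hani \cite{FGH}. They asked whether Sobolev norms can grow under that flow, and hence under \eqref{NLS}. We show that they can. No roughness of the data, no slow spatial decay and no external forcing is needed.

\subsection{Physical context}
Equation \eqref{NLS} models a Bose--Einstein condensate which is held in two directions and released in the third. The cloud expands along the $x$ axis and its density drops like $1/t$. The conservation laws keep the $H^1$ norm of a small solution bounded, and one might expect the transverse profile of such a dilute cloud to remain smooth uniformly in time. Our main result says that this is false. Here $\SSS$ is the Schwartz space and $H^s$ is the ordinary Sobolev space.

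\begin{theorem}\label{thm1}
Let $\kappa=\pm1$. Every neighbourhood of $0$ in $\SSS(\R^3)$ contains an initial datum whose solution $U\in\mathcal C([0,\infty);\SSS(\R^3))$ of \eqref{NLS} satisfies, for every $s>3$,
\[
(\log t)^{\frac s3-1-o(1)}\le\|U(t)\|_{H^s(\R^3)}\le C_s(\log t)^{s-1}\qquad\text{as }t\to+\infty .
\]
In particular $\|U(t)\|_{H^s}\to+\infty$ for every $s>3$.
\end{theorem}

\subsection{Mathematical framework and results}
The problem of unbounded Sobolev orbits for confined Schr\"odinger equations goes back to Bourgain \cite{Bou}. On $\T^2$, arbitrarily large finite growth was found in \cite{CKSTT}, and a polynomial bound on the time needed in \cite{GK}. Hani \cite{Hani} obtained unbounded orbits for the resonant system, and Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} carried them over to $\R\times\T^2$ by modified scattering. Recently Chen \cite{Chen1} constructed solutions on $\T^2$ with data in $H^s$ whose $H^s$ norm tends to infinity, and announced a version for smooth data in \cite{Chen2}. All these works use rectangles of resonant lattice points, and Chen also uses the integrable one-dimensional solutions. The harmonic oscillator offers neither.

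In a harmonic trap, polynomial upper bounds are known \cite{PTV}. The examples of growth that we know of in the literature involve a time-dependent perturbation, of the linear equation \cite{Del,Mas,FR} or of the cubic one \cite{Cha}, or else a system of coupled lowest Landau level equations \cite{ST}.

Let $\Ho=-\Delta_y+|y|^2$ on $\R^2$, and let $\HH^s$ be the domain of $\Ho^{s/2}$. These norms define the topology of $\SSS(\R^2)$. The (CR) equation is
\begin{equation}\label{CR}
i\partial_\tau g=\kappa\,\TT(g,g,g),\qquad
\TT(f_1,f_2,f_3)=\frac1\pi\int_0^\pi e^{it\Ho}\big(e^{-it\Ho}f_1\,\ov{e^{-it\Ho}f_2}\,e^{-it\Ho}f_3\big)\,dt .
\end{equation}
Theorem~\ref{thm1} will be deduced from the following statement.

\begin{theorem}\label{thm2}
There is a family $(g_T)_{T\ge2}$ of Schwartz solutions of \eqref{CR} such that, as $T\to\infty$,
\begin{align*}
\|g_T(0)\|_{\HH^\sigma}&=O\big((\log T)^{-m}\big)&&\text{for all }\sigma,m\ge0,\\
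\inf_{T\le\tau\le2T}\|g_T(\tau)\|_{\HH^s}&\ge T^{\frac s3-1-o(1)}&&\text{for all }s>3 .
\end{align*}
\end{theorem}

The index $\sigma$ is unrelated to $s$. Thus no estimate $\sup_\tau\|g(\tau)\|_{\HH^s}\le C$ holds on a ball of $\HH^\sigma$ centred at $0$, however many derivatives one is willing to lose. This is the feature that gives Schwartz data in Theorem~\ref{thm1}. The same construction applies to the fully trapped equation
\begin{equation}\label{GP}
i\partial_tu=\Ho u+\kappa|u|^2u,\qquad y\in\R^2 .
\end{equation}

\begin{theorem}\label{thm3}
There is a family $(u_T)_{T\ge2}$ of global Schwartz solutions of \eqref{GP} such that, as $T\to\infty$,
\begin{align*}
\|u_T(0)\|_{\HH^\sigma}&=O(T^{-1/4})&&\text{for all }\sigma\ge0,\\
\sup_{0\le t\le T}\|u_T(t)\|_{H^s(\R^2)}&\ge T^{\frac{s-6}9-o(1)}&&\text{for all }s>6 .
\end{align*}
\end{theorem}

We do not expect the thresholds $3$ and $6$ to be optimal, and we prove nothing about the lower norms. Also, Theorems~\ref{thm2} and~\ref{thm3} are about families of solutions. We do not obtain a single Schwartz solution of \eqref{CR} or \eqref{GP} with unbounded norms.

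\subsection{Ideas of the proof and comments}
The following description is heuristic, and is not used in the proofs. A Gaussian, placed anywhere in phase space, is a stationary wave of \eqref{CR}. So is a sum of Gaussians, up to a tiny error, if their classical trajectories never meet. A weak wave of frequency $N$ then behaves like a particle moving on a straight ray, with conserved energy
\[
h\approx N^{-1}\times(\text{integral of the density of the Gaussians along the ray}).
\]
For $N$ to increase by a large factor, this line integral must increase by the same factor.

We catch the ray in a corridor of half-width $B$, whose walls are Gaussians. The line integral is then of size $e^{-B^2}$. The time at which the ray crosses the corridor drifts slowly and monotonically, and the walls close in as it drifts. The Gaussians sit at different places along the corridor, so it can close while they remain far from one another. The ray cannot pass through a wall at fixed $h$ unless its frequency is very large. As a result, the frequency is multiplied by almost $e^{B^2}$, whereas each Sobolev norm of the Gaussians is only a power of $B$.

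Acceleration by moving walls is Fermi's idea \cite{Fer}. We make it rigorous by a positive commutator estimate. The use of such estimates to prove growth of Sobolev norms is due to Maspero \cite{Mas}, and to Maspero and Murgante \cite{MM} for a nonlinear equation. In \cite{Mas} the averaged Hamiltonian has an escape function and continuous spectrum. Ours is a positive compact operator, so that escape can only last a finite time, and the geometry has to make this time long.

Finally, the asymptotic dynamics of \eqref{NLS} consists of one copy of \eqref{CR} for each axial velocity. We place the solutions $g_{2^k}$ of Theorem~\ref{thm2} on disjoint intervals of velocities and solve \eqref{NLS} from $t=+\infty$. The passage from the resonant system to the equation by a modified wave operator follows \cite{HPTV,HT}. The smallness required in \cite{HT} depends on the Sobolev index, and the solution there has only one weight. We therefore prove a version in the Schwartz class.

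\subsection{Plan of the paper}
Section~\ref{sec2} collects notation and standard estimates. In Section~\ref{sec3} we introduce the eight Gaussians and reduce the nonlinear problem to a linear one, which is solved in Section~\ref{sec4}. The three theorems are proved in Section~\ref{sec5}. Section~\ref{sec6} contains the computation of a symbol used in Section~\ref{sec4}.

\section{Notations and preliminary estimates}\label{sec2}

\subsection{Standard notations}
We write $\|\cdot\|$ for the $L^2$ norm and for the operator norm on $L^2$, and $\langle f,g\rangle=\int f\bar g$. The Fourier transform on $\R^2$ is unitary, and $D=-i\nabla_y$. The eigenvalues of $\Ho$ are $\lambda_n=2n+2$, with spectral projections $\Pi_n$, so that $e^{-i\pi\Ho}=I$. We recall that $\|f\|_{\HH^s}\approx\|f\|_{H^s}+\|\widehat f\|_{H^s}$. We use the usual Strichartz estimates for $e^{-it\Ho}$ on bounded time intervals and the local theory built on them \cite{Car}.

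\subsection{The nonlinearity}
The following facts can be found in \cite[Section 3]{HT} and \cite{GHT}. One has
\begin{equation}\label{Tforms}
\begin{split}
\TT(f_1,f_2,f_3)&=\sum_{n_1+n_3=n_2+n_4}\Pi_{n_4}\big(\Pi_{n_1}f_1\,\ov{\Pi_{n_2}f_2}\,\Pi_{n_3}f_3\big)\\
&=\frac2\pi\int_\R e^{-it\Delta}\big(e^{it\Delta}f_1\,\ov{e^{it\Delta}f_2}\,e^{it\Delta}f_3\big)\,dt .
\end{split}
\end{equation}
The trilinear map $\TT$ is bounded on $L^2$ and on $\HH^\sigma$ for $\sigma\ge1$. It commutes with translations, with multiplication by $e^{i\eta\cdot y}$, with the Fourier transform and with complex conjugation. Schwartz data give global Schwartz solutions of \eqref{CR}, whose $L^2$ and $\HH^1$ norms are conserved. If $g$ is a solution and $a\in\R$, then $a\,g(a^2\tau)$ is a solution. Conjugation exchanges the two signs of $\kappa$ in \eqref{CR}.

By \eqref{Tforms}, H\"older's inequality and the $L^4$ Strichartz estimate,
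\begin{equation}\label{pair}
|\langle\TT(f_1,f_2,f_3),f_4\rangle|\lesssim\|e^{it\Delta}f_a\,e^{it\Delta}f_b\|_{L^2(\R\times\R^2)}\|f_c\|\,\|f_d\|
\end{equation}
whenever $\{a,b,c,d\}=\{1,2,3,4\}$. For $\varphi=\pi^{-1/2}e^{-|y|^2/2}$, the first formula in \eqref{Tforms} gives
\begin{equation}\label{rankone}
\TT(\varphi,f,\varphi)=\omega\,\ov{\langle f,\varphi\rangle}\,\varphi,\qquad\omega=\frac1{2\pi},
\end{equation}
since $n_1=n_3=0$ forces $n_2=n_4=0$.

\subsection{Preliminary estimates}
We need the local smoothing effect in the following form.

\begin{lemma}\label{smoothing}
$\displaystyle\int_0^\pi\|\langle y\rangle^{-1}e^{-it\Ho}f\|^2dt\lesssim\|\Ho^{-1/4}f\|^2$.
\end{lemma}

\begin{proof}
By orthogonality in $t$, it suffices to show $\|\langle y\rangle^{-1}\Pi_nf\|^2\lesssim n^{-1/2}\|f\|^2$ for $n\ge1$. The normalized Hermite functions on $\R$ satisfy $|\phi_a(z)|\lesssim a^{-1/4}$ for $|z|\le\sqrt a$ \cite[Lemma 1.5.1]{Tha}, whence $\|\langle z\rangle^{-1}\phi_a\|^2\lesssim a^{-1/2}$. Write $\Pi_nf=\sum_{a+b=n}c_a\phi_a(y_1)\phi_b(y_2)$. For the terms with $a\ge n/2$, use $\langle y\rangle\ge\langle y_1\rangle$ and orthogonality in $y_2$. The other terms are treated symmetrically.
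\end{proof}

\section{The resonant system}\label{sec3}

\subsection{An upper bound}

\begin{lemma}\label{upper}
If $g(0)$ ranges over a bounded subset of $\SSS(\R^2)$, then the solutions of \eqref{CR} satisfy $\|g(\tau)\|_{\HH^s}\le C_s\langle\tau\rangle^{s-1}$ for all $s\ge1$.
\end{lemma}

\begin{proof}
By interpolation with $\HH^1$, we may take $s=2m$ with $m\ge2$ an integer. After symmetrization, $\frac d{d\tau}\|\Ho^mg\|^2$ is a constant multiple of the imaginary part of
\[
\sum_{n_1+n_3=n_2+n_4}\big(\lambda_{n_1}^{2m}-\lambda_{n_2}^{2m}+\lambda_{n_3}^{2m}-\lambda_{n_4}^{2m}\big)\int\Pi_{n_1}g\,\ov{\Pi_{n_2}g}\,\Pi_{n_3}g\,\ov{\Pi_{n_4}g}.
\]
Add and subtract $(\lambda_{n_1}+\lambda_{n_3})^{2m}=(\lambda_{n_2}+\lambda_{n_4})^{2m}$. It then suffices to bound $\langle\TT(\Ho^ag,g,\Ho^bg),g\rangle$ with $a,b\ge1$ and $a+b=2m$. Decompose $g$ into pieces $g_M$ on which $\Ho\sim M$, with $M$ dyadic. Only terms with $\max(M_1,M_3)\sim\max(M_2,M_4)$ occur, and $M_1^aM_3^b\le\max(M_1,M_3)^{2m-1}\min(M_1,M_3)$. The $L^2$ bound for $\TT$, Cauchy--Schwarz and interpolation between $\HH^1$ and $\HH^{2m}$ give
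\[
\Big|\frac d{d\tau}\|g\|_{\HH^{2m}}^2\Big|\lesssim\|g\|_{\HH^{2m-1}}^2\Big(\sum_MM\|g_M\|\Big)\Big(\sum_M\|g_M\|\Big)\lesssim\|g\|_{\HH^{2m}}^{2-\frac1{2m-1}} .
\]
The lemma follows by integration.
\end{proof}

\subsection{Eight Gaussians}\label{eight}
Fix $0<\eps\le1/10$. Let $B$ be a large parameter, and set
\[
\Lambda=e^{B^2},\qquad L=B^{10}.
\]
Until the end of Section~\ref{sec4}, and in Section~\ref{sec6}, constants may depend on $\eps$ but not on $B$. A quantity is called \emph{negligible}, and denoted by $\negl$, if its norm is $O(\Lambda^{-M})$ for every $M$. Any power of $B$ is eventually smaller than any positive power of $\Lambda$.

Enumerate $\{\pm1\}^3$ as $(\alpha_j,\beta_j,\gamma_j)$, $1\le j\le8$, and put
\[
L_j=L+jB^5,\qquad a_j=(\alpha_jL_j,\beta_jB),\qquad\eta_j=(0,\gamma_jL_j),\qquad\varphi_j(y)=e^{i\eta_j\cdot y}\varphi(y-a_j).
\]
Then $\|\varphi_j\|_{\HH^\sigma}\lesssim L^\sigma$ and
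\begin{equation}\label{gauss}
|e^{it\Delta}\varphi_j(y)|^2=\frac1{\pi(1+4t^2)}\exp\Big(-\frac{|y-X_j(t)|^2}{1+4t^2}\Big),\qquad X_j(t)=a_j+2t\eta_j .
\end{equation}
For $j\ne l$, the first coordinates of $X_j(t)$ and $X_l(t)$ differ by at least $B^5$, and the second ones by at least $2|t|B^5-2B$. Thus $|X_j(t)-X_l(t)|\gtrsim B^5\sqrt{1+4t^2}$ for all $t$, and
\begin{equation}\label{apart}
|\langle\varphi_j,\varphi_l\rangle|+\|e^{it\Delta}\varphi_j\,e^{it\Delta}\varphi_l\|_{L^2(\R\times\R^2)}\lesssim e^{-cB^{10}}=\negl .
\end{equation}
Define the bounded nonnegative operators $\AAA_j=\TT(\varphi_j,\varphi_j,\cdot)$, and
\begin{equation}\label{defA}
\AAA=2\sum_j\AAA_j=\int_\R e^{-it\Delta}V(t)e^{it\Delta}dt,\qquad V=\frac4\pi\sum_j|e^{it\Delta}\varphi_j|^2 .
\end{equation}
Let $P=\mathbf 1_{|D|\ge\Lambda^{1-3\eps}}$. The next result is proved in Section~\ref{sec4}.

\begin{proposition}\label{linear}
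For $B$ large there is $w_0\in\SSS(\R^2)$ with $\|w_0\|=1$, with $\widehat{w_0}$ supported in $\{|\xi|\ge\Lambda^\eps/2\}$, and with $\|w_0\|_{\HH^\sigma}\le C_\sigma\Lambda^{\eps\sigma}$ for all $\sigma\ge0$, such that
\[
\|Pe^{-i\tau\AAA}w_0\|\ge\Lambda^{-2\eps}\qquad\text{for }\Lambda^{3-2\eps}\le\tau\le\Lambda^{3-\eps}.
\]
\end{proposition}

\subsection{The nonlinear cascade}
Set
\begin{equation}\label{data}
\delta=\Lambda^{-3-2\eps},\qquad g_0=\sum_j\varphi_j+\delta w_0 .
\end{equation}
Then $\|g_0\|\le9$ and $\|g_0\|_{\HH^{1/\eps}}\lesssim L^{1/\eps}$. We allow a forcing term in the next statement, in view of Theorem~\ref{thm3}.

\begin{proposition}\label{nonlinear}
Let $g:[0,\Lambda^{3-\eps}]\to L^2$ be Lipschitz, with $g(0)=g_0$ and $\|i\partial_\tau g-\TT(g,g,g)\|\lesssim\delta^2$. If $B$ is large, then
\[
\|Pg(\tau)\|\ge\tfrac12\Lambda^{-3-4\eps}\qquad\text{for }\Lambda^{3-2\eps}\le\tau\le\Lambda^{3-\eps}.
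\]
\end{proposition}

\begin{proof}
Put $c_j=\langle g,\varphi_j\rangle$ and $r=g-\sum_jc_j\varphi_j$. Since $\langle w_0,\varphi_j\rangle$ is negligible, $c_j(0)=1$ and $r(0)=\delta w_0$ up to negligible errors. We work on the largest initial interval on which $|c_j|\le2$ and $\|r\|\le2\delta$. There $\langle r,\varphi_j\rangle$ is negligible, by \eqref{apart}.

Expand $\TT(g,g,g)$. The terms containing two different Gaussians are negligible by \eqref{pair} and \eqref{apart}. The identity \eqref{rankone} holds for each $\varphi_j$ by symmetry, so $\TT(\varphi_j,r,\varphi_j)$ is negligible and $\AAA_j\varphi_j=\omega\varphi_j$. Therefore
\[
i\partial_\tau g=\omega\sum_j|c_j|^2c_j\varphi_j+2\sum_j|c_j|^2\AAA_jr+O(\delta^2).
\]
For all $j,l$, the number $\langle\AAA_jr,\varphi_l\rangle=\langle r,\AAA_j\varphi_l\rangle$ is negligible. Hence $i\dot c_l=\omega|c_l|^2c_l+O(\delta^2)$, which gives
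\[
\big||c_l|^2-1\big|\lesssim\Lambda^{3-\eps}\delta^2\le\delta .
\]
Subtracting the equations for the $c_l$, we find $i\partial_\tau r=\AAA r+O(\delta^2)$. As $e^{-i\tau\AAA}$ is unitary,
\[
\|r(\tau)-\delta e^{-i\tau\AAA}w_0\|\lesssim\Lambda^{3-\eps}\delta^2=\Lambda^{-3\eps}\delta .
\]
These bounds improve the ones assumed, so they hold on all of $[0,\Lambda^{3-\eps}]$. Since $P\varphi_j$ is negligible, the result follows from Proposition~\ref{linear}.
\end{proof}

\section{Structure of the linearized flow}\label{sec4}

This section is devoted to the proof of Proposition~\ref{linear}.

\subsection{Ray coordinates}\label{calc}
On the half-plane $\xi_1>0$ we use the variables $\zeta=(E,k)=(|\xi|^2,\xi_2)$, and we write
\[
N=\xi_1=\sqrt{E-k^2},\qquad\theta=k/N .
\]
The operator $\UU f(\zeta)=(2N)^{-1/2}\widehat f(N,k)\mathbf 1_{E>k^2}$ satisfies $\UU^*\UU=\mathbf 1_{D_1>0}$ and $\UU\UU^*=\mathbf 1_{E>k^2}$. Let $q=(q_1,q_2)$ be the variable dual to $\zeta$. A point $(q,\zeta)$ represents the ray of slope $\theta$ and speed $2|\xi|$ which crosses $\{y_1=0\}$ at time $-q_1$ and height $q_2$. We use the Weyl quantization
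\[
b^wF(\zeta)=\frac1{(2\pi)^2}\iint e^{iq\cdot(\zeta'-\zeta)}\,b\Big(q,\frac{\zeta+\zeta'}2\Big)F(\zeta')\,d\zeta'dq,\qquad\Op(b)=\UU^*b^w\UU ,
\]
and the bracket $\{a,b\}=\partial_\zeta a\cdot\partial_qb-\partial_qa\cdot\partial_\zeta b$. Set
\[
p=(q_2,\,L\theta,\,2Lq_1),\qquad |p|_1=|p_1|+|p_2|+|p_3|,
\]
and define the decreasing family of regions
\[
\RR_i=\big\{|p|_1<B-i,\quad i\Lambda^{\eps/2}<N<\Lambda/i\big\},\qquad1\le i\le5 .
\]

Let $m$ be a function on $\RR_1$ lying between two fixed powers of $\Lambda$. We say that $b\in S(m)$ if $b\in\mathcal C_c^\infty(\RR_1)$ and
\begin{equation}\label{class}
|\partial_q^\alpha\partial_E^i\partial_k^jb|\le CB^CN^{-2i-j}m,
\end{equation}
with $C$ depending on $\alpha,i,j$. If $\hbar=\Lambda^{-\eps/2}$, each derivative of $b(q,\zeta/\hbar)$ is bounded by $CB^C\sup_{\supp b}m$. So the semiclassical calculus for bounded symbols \cite[Chapter 4]{Zw} applies. It gives the following properties, in which asymptotic series are summed by Borel's lemma without enlarging supports.
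\begin{enumerate}[(a)]
\item $\|\Op(b)\|\lesssim B^C\sup_{\supp b}m$, and $\Op(b)^*=\Op(\bar b)$.
\item The kernel of $b^w$ is negligible where $|\zeta-\zeta'|\ge\Lambda^{\eps/4}$. In particular, if $N\ge N_1$ on $\supp b$, then $\Op(b)=\mathbf 1_{|D|\ge N_1/2}\Op(b)\mathbf 1_{|D|\ge N_1/2}+\negl$.
\item If $b\in S(m)$ and $b'\in S(m')$, then $\Op(b)\Op(b')=\Op(b\#b')+\negl$. Here $b\#b'$ is the Moyal series $bb'+\frac1{2i}\{b,b'\}+\cdots$. Its $l$-th term is bilinear in the derivatives of order $l$ of $b$ and $b'$, and belongs to $S(mm'N^{-l})$.
\item Let $\psi,\psi'\in S(1)$ be real, with $\psi'=1$ on $\supp\psi$. If $b\in S(m)$ is real and $b\gtrsim m$ on $\supp\psi'$, then $\Op(\psi)\Op(b)\Op(\psi)\ge-\negl$.
\end{enumerate}
To see (d), solve $\varsigma\#\varsigma=b$ term by term on $\supp\psi$, with $\varsigma\in S(m^{1/2})$ real and with leading term $\psi'\sqrt b$. The regularity of $m$ plays no role in any of this. The weights are only used pointwise on the terms of the expansions, and the remainders are smaller than any power of $\Lambda$.

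Define
\[
W(p)=\sum_{e\in\{\pm1\}^3}e^{-(B-e\cdot p)^2},\qquad m_0=\frac{W(p)}N,\qquad f=-q_1E-\frac14q_2k .
\]
On $\RR_1$ we have
\begin{equation}\label{Wlow}
8\ge W(p)\ge e^{-(B-|p|_1)^2}\ge\Lambda^{-1}.
\end{equation}
The next lemma is proved in Section~\ref{sec6}.

\begin{lemma}\label{symbol}
There is a real symbol $\sfa\in S(m_0)$ such that
\[
\AAA\Op(b)=\Op(\sfa)\Op(b)+\negl
\]
for every $b\in S(m)$ supported in $\RR_2$. On $\RR_2$, with $c_0=2\pi^{-3/2}$,
\[
\sfa=c_0m_0+O(B^{-1}m_0),\qquad\{\sfa,f\}=c_0\{m_0,f\}+O(B^{-1}m_0).
\]
\end{lemma}

By taking adjoints, the analogous identity holds for $\Op(b)\AAA$. The reason for our choice of geometry is the following inequality.

\begin{lemma}\label{escape}
On $\RR_1$, we have $\{m_0,f\}\ge\frac12m_0$.
\end{lemma}

\begin{proof}
The vector field $Z=\{\cdot,f\}$ is
\[
Z=-E\partial_E-\tfrac14k\partial_k+q_1\partial_{q_1}+\tfrac14q_2\partial_{q_2}.
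\]
One computes $ZN=-(\frac12+\frac{\theta^2}4)N$ and $Z\theta=\frac14(1+\theta^2)\theta$. Hence
\[
N\,Zm_0=\Big(\frac12+\frac{\theta^2}4\Big)W+\frac14p_1\partial_1W+\frac{1+\theta^2}4p_2\partial_2W+p_3\partial_3W .
\]
The function $W$ is even in each variable. It is convex on $\{|p|_1\le B-1\}$, because $e^{-z^2}$ is convex for $z\ge1$. So $p_l\partial_lW\ge0$ for $l=1,2,3$.
\end{proof}

\subsection{The initial wave}
Put $N_0=\Lambda^\eps$ and $h=\Lambda^{-1-\eps}$. Fix $\phi\in\mathcal C_c^\infty(\R^2)$ with $\|\phi\|=1$, and let
\[
w_0=\UU^*F_0,\qquad F_0(E,k)=N_0^{-1/2}\phi\Big(\frac{E-N_0^2}{N_0^{1/2}},\frac k{N_0^{1/2}}\Big),\qquad w(\tau)=e^{-i\tau\AAA}w_0 .
\]
Then $\|w_0\|=1$, and $\widehat{w_0}=(2\xi_1)^{1/2}F_0(|\xi|^2,\xi_2)$ is supported where $|\xi|=(1+o(1))N_0$. Each $\xi$ derivative costs at most $CN_0^{1/2}$, so $\|w_0\|_{\HH^\sigma}\lesssim N_0^\sigma$.

In the dual variable, $F_0$ decays rapidly at the scale $|q|\sim N_0^{-1/2}$. Let $\psi_0\in S(1)$ be real, equal to $1$ on $\{|p|_1\le1/B,\ |N/N_0-1|\le1/8\}$, and supported in the set obtained by doubling both bounds. Then $w_0=\Op(\psi_0)w_0+\negl$. On the set obtained by tripling the bounds, $W\approx\Lambda^{-1}$ and $m_0\approx h$.

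Lemma~\ref{symbol} together with (a) and (c) now bounds $\AAA^lw_0$. Property (d), applied to $b=\sfa-ch\psi'$ with $c$ small, bounds $\langle\AAA w_0,w_0\rangle$ from below. Both quantities are preserved by the flow in the following sense: for all $\tau$ and all $l\ge1$,
\begin{equation}\label{energy}
\|\AAA^lw(\tau)\|\le C_lB^{C_l}h^l,\qquad\langle\AAA w(\tau),w(\tau)\rangle\gtrsim h .
\end{equation}

\subsection{The high frequency estimate}

\begin{lemma}\label{speed}
For $0\le\tau\le\Lambda^{3-\eps}$, the function $\mathbf 1_{|D|\ge\Lambda/20}\,w(\tau)$ is negligible.
\end{lemma}

\begin{proof}
For a $\pi$-periodic potential $Y(t,y)$, write $\mathcal B[Y]=\frac1\pi\int_0^\pi e^{it\Ho}Y(t)e^{-it\Ho}dt$. By \eqref{CR}, $\AAA=\mathcal B[Y]$ with
\[
Y=2\sum_j|e^{-it\Ho}\varphi_j|^2=\frac2\pi\sum_je^{-|y-a_j\cos2t-\eta_j\sin2t|^2},\qquad|\partial_t^lY|\lesssim B^{C_l}\langle y\rangle^{-2}.
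\]
Integration by parts in $t$ gives $[\Ho,\mathcal B[Y]]=i\mathcal B[\partial_tY]$. Thus, for an integer $m\ge2$,
\[
i\partial_\tau\Ho^mw=\AAA\Ho^mw+\sum_{l=1}^m\binom mli^l\,\mathcal B[\partial_t^lY]\Ho^{m-l}w .
\]
By Lemma~\ref{smoothing} and interpolation with $\|w\|=1$,
\[
\frac d{d\tau}\|\Ho^mw\|^2\lesssim B^C\|\Ho^{m-5/4}w\|\,\|\Ho^{m-1/4}w\|\le B^C\|\Ho^mw\|^{2-\frac3{2m}} .
\]
Hence $\|\Ho^mw(\tau)\|\lesssim(N_0^3+B^C\tau)^{2m/3}\lesssim\Lambda^{2m(1-\eps/4)}$. As $m$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The wave stays in the corridor}
Let $\psi\in S(1)$ be real, supported in $\RR_4$ and equal to $1$ on $\RR_5$.

\begin{lemma}\label{trap}
For $0\le\tau\le\Lambda^{3-\eps}$, we have $w(\tau)=\Op(\psi)w(\tau)+\negl$.
\end{lemma}

\begin{proof}
This holds at $\tau=0$, since $\psi=1$ on $\supp\psi_0$. By Duhamel's formula it suffices to show that $[\AAA,\Op(\psi)]w$ is negligible. By Lemma~\ref{symbol} and (c), the commutator is $\Op(b)+\negl$, with $b\in S(1)$ supported in $\RR_4\setminus\RR_5$. Split $b=b_1+b_2$, with $N\ge\Lambda/10$ on $\supp b_1$ and $N\le\Lambda/6$ on $\supp b_2$. Then $\Op(b_1)w$ is negligible by (b) and Lemma~\ref{speed}.

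On $\supp b_2$, either $N\le5\Lambda^{\eps/2}$ or $|p|_1\ge B-5$. In both cases \eqref{Wlow} gives
\[
m_0\gtrsim\Lambda^{\eps/2}h .
\]
Since $\sfa\approx m_0$ on $\RR_2$, we can divide by $\sfa$ term by term in the Moyal series. Doing so $l$ times, we obtain $b^{(l)}\in S(m_0^{-l})$, supported in $\supp b_2$, such that $\Op(b_2)=\Op(b^{(l)})\AAA^l+\negl$. By (a) and \eqref{energy},
\[
\|\Op(b_2)w\|\lesssim B^{C_l}(\Lambda^{\eps/2}h)^{-l}h^l=B^{C_l}\Lambda^{-l\eps/2},
\]
and $l$ is arbitrary.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{linear}}
Let $\psi'\in S(1)$ be real, supported in $\RR_2$ and equal to $1$ on $\RR_3$. Then $\psi'f\in S(N^2)$. Consider
\[
I(\tau)=\langle\Op(\psi'f)w(\tau),w(\tau)\rangle,\qquad I'(\tau)=\langle i[\AAA,\Op(\psi'f)]w,w\rangle .
\]
Since $f$ is a polynomial of degree two, the symbol of this commutator is exactly $\{\sfa,f\}$ on $\RR_3$. By Lemmas~\ref{symbol} and~\ref{escape}, the symbol $\{\sfa,f\}-\frac14\sfa\in S(m_0)$ is $\gtrsim m_0$ on $\RR_2$. Using Lemma~\ref{trap}, then (d), and then \eqref{energy}, we get
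\[
I'(\tau)\ge\tfrac14\langle\AAA w,w\rangle-\negl\gtrsim h,\qquad0\le\tau\le\Lambda^{3-\eps}.
\]
Also $|I(0)|\lesssim B^CN_0^2$. Therefore $I(\tau)\gtrsim\Lambda^{2-3\eps}$ for $\Lambda^{3-2\eps}\le\tau\le\Lambda^{3-\eps}$.

On the other hand, split $\psi'f$ smoothly at $N\sim\Lambda^{1-2\eps}$. Properties (a) and (b) give
\[
|I(\tau)|\lesssim B^C\Lambda^{2-4\eps}+B^C\Lambda^2\|Pw(\tau)\|^2 .
\]
It follows that $\|Pw(\tau)\|^2\gtrsim B^{-C}\Lambda^{-3\eps}$, which exceeds $\Lambda^{-4\eps}$ for large $B$. \qed

\section{Proof of the main results}\label{sec5}

\subsection{Finite cascades}
Let $\eps=1/l$, with $l\ge10$ an integer. We take $\kappa=1$. For $\kappa=-1$, replace $g_0$ by $\ov{g_0}$ and apply Proposition~\ref{nonlinear} to $\bar g$.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $T=\Lambda^3$, let $g$ solve \eqref{CR} with the datum \eqref{data}, and set $g_T(\tau)=\Lambda^{-\eps}g(\Lambda^{-2\eps}\tau)$. For $T$ large depending on $l$, we have $\|g_T(0)\|_{\HH^l}\le(\log T)^{-l}$. Moreover, Proposition~\ref{nonlinear} gives
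\[
\|g_T(\tau)\|_{H^s}\ge\tfrac12\Lambda^{s-3-(3s+5)\eps}\qquad\text{for }T\le\tau\le2T\text{ and all }s\ge0 .
\]
It remains to let $l=l(T)$ tend to infinity slowly enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $T=\Lambda^{9+3\eps}$, and let $u$ solve \eqref{GP} with $u(0)=\delta g_0$. For $T$ large depending on $l$, we have $\|u(0)\|_{\HH^l}\le\Lambda^{-3}\le T^{-1/4}$. The mass is small and conserved, so $u$ is global and remains in $\SSS$.

Put $f_m=\delta^{-1}u(m\pi)$. On $[m\pi,(m+1)\pi]$, the Strichartz estimates show that $u$ is $O(\delta)$ in $L^4_{t,y}$, and differs from $\delta e^{-it\Ho}f_m$ by $O(\delta^3)$ in this norm. Inserting this into Duhamel's formula, and using $e^{-i\pi\Ho}=I$, we obtain
\[
f_{m+1}=f_m-i\pi\delta^2\,\TT(f_m,f_m,f_m)+O_{L^2}(\delta^4).
\]
Hence the piecewise linear function $g$ with $g(m\pi\delta^2)=f_m$ satisfies the assumptions of Proposition~\ref{nonlinear}. At a time $m\pi\le\delta^{-2}\Lambda^{3-\eps}=T$, we get
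\[
\|u(m\pi)\|_{H^s}\ge\tfrac12\Lambda^{s-6-(3s+6)\eps}\qquad\text{for all }s\ge0 .
\]
Again we let $l=l(T)$ tend to infinity slowly.
\end{proof}

\subsection{Modified wave operators in the Schwartz class}
Let $\DD=-\partial_x^2+\Ho$. We denote by $\Gamma$ any of the operators
\[
\partial_x,\qquad x+2it\partial_x,\qquad e^{-it\Ho}y_le^{it\Ho},\qquad e^{-it\Ho}\partial_{y_l}e^{it\Ho}\quad(l=1,2).
\]
They commute with $i\partial_t-\DD$, and they obey the rule
\[
\Gamma(f_1\bar f_2f_3)=(\Gamma f_1)\bar f_2f_3\pm f_1\ov{\Gamma f_2}f_3+f_1\bar f_2\,\Gamma f_3 .
\]
Let $\|e(t)\|_{X^n}$ be the sum of the norms $\|\Gamma^\alpha e(t)\|$ over all words $\Gamma^\alpha$ of length at most $n$. At each time these norms define the topology of $\SSS(\R^3)$. Uniformly in $t$, $X^n$ controls $H^n(\R^3)$, and so $X^2$ controls $L^\infty$. For a function $G(v,y)$, set
\[
\mathcal L_tG(x,y)=(2t)^{-1/2}e^{ix^2/4t}\,\big(e^{-it\Ho}G\big)\Big(\frac x{2t},y\Big).
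\]
The map $\mathcal L_t$ is unitary on $L^2$. It intertwines the operators $\Gamma$ with $iv+\frac1{2t}\partial_v$, $i\partial_v$, $y_l$ and $\partial_{y_l}$.

\begin{proposition}\label{wave}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $G(\tau,v,y)$ vanish for $|v|\ge1$, and solve \eqref{CR} for each $v$. Assume that for $\tau\ge0$, $v\in\R$ and all $m,\sigma$,
\begin{equation}\label{hyp}
\|G(\tau,v)\|_{\HH^1}\le\varepsilon_0,\qquad\|\partial_v^mG(\tau,v)\|_{\HH^\sigma}\le K_{m,\sigma}\langle\tau\rangle^{K_{m,\sigma}} .
\end{equation}
Then there are $T_0$ and a solution $U\in\mathcal C([T_0,\infty);\SSS(\R^3))$ of \eqref{NLS} such that, for all $n$,
\[
\big\|U(t)-\mathcal L_tG(\tfrac12\log t)\big\|_{X^n}\le C_nt^{-1/2}.
\]
The numbers $T_0$ and $C_n$ depend only on the $K_{m,\sigma}$.
\end{proposition}

\begin{proof}
We write $\ell(t)$ for any quantity of the form $C(\log t)^C$, where $C$ may depend on the $K_{m,\sigma}$ and on the number of derivatives considered.

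\smallskip
\noindent\textbf{Step 1: an approximate solution.}
The function $\mathcal L_tF(t)$ solves \eqref{NLS} if and only if
\[
i\partial_tF+\frac1{4t^2}\partial_v^2F=\frac\kappa{2t}\mathcal N_t(F),\qquad\mathcal N_t(F)=e^{it\Ho}\big(|e^{-it\Ho}F|^2e^{-it\Ho}F\big).
\]
The cubic map $\mathcal N_t$ is $\pi$-periodic in $t$ with mean $\TT$. So $\mathcal M_t=\int_0^t(\mathcal N_{t'}-\TT)\,dt'$ is a cubic map which is bounded on $\HH^\sigma$, $\sigma\ge2$, uniformly in $t$. With $G$ evaluated at $\tau=\frac12\log t$, set
\[
U_a=\mathcal L_t\Big(G+\frac\kappa{2it}\mathcal M_t(G)\Big),\qquad\mathcal E=(i\partial_t-\DD)U_a-\kappa|U_a|^2U_a .
\]
The terms of order $t^{-1}$ in $\mathcal E$ cancel. By \eqref{hyp},
\begin{equation}\label{Ua}
\|\mathcal E\|_{X^n}\le t^{-2}\ell(t),\qquad\|\Gamma^\alpha U_a\|_{L^\infty}\le t^{-1/2}\ell(t),\qquad\|U_a-\mathcal L_tG\|_{X^n}\le t^{-1}\ell(t).
\end{equation}

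\smallskip
\noindent\textbf{Step 2: a linear estimate.}
The logarithm in the $L^\infty$ bound prevents a direct use of Gronwall's lemma, and we remove it by averaging in time. Suppose that $(i\partial_t-\DD)z=F$ on an interval $J\subset[T,2T]$, with $T$ large. Put $M=\sup_J\|z\|$ and $\Phi=\|F\|_{L^1(J;L^2)}$. We claim that
\begin{equation}\label{kato}
\int_J\|U_az\|^2dt\le C_*\varepsilon_0^2M^2+T^{-1/5}(M+\Phi)^2,
\end{equation}
where $C_*$ is an absolute constant.

The function $\mu(t,x)=\|U_a(t,x,\cdot)\|_{L^\infty_y}^2$ is supported in $|x|\le4T$ and is at most $T^{-1}\ell(T)$. Split $z=z_1+z_2$, where $z_1$ contains the $x$-frequencies of size at most $T^{1/2}$. The flow $e^{-it\Ho}$ is unitary on $L^2_y$, so the one-dimensional smoothing estimate \cite{KPV} gives
\[
\sup_x\int_J\|z_2(t,x,\cdot)\|_{L^2_y}^2dt\lesssim T^{-1/2}(M+\Phi)^2 .
\]
The contribution of $z_2$ to \eqref{kato} is therefore at most $T^{-1/2}\ell(T)(M+\Phi)^2$.

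For $z_1$, cut $J$ into at most $T+1$ intervals $J'$ of length at most $1$, and pick $t'\in J'$. Take a smooth nonnegative partition of unity $(\chi_i)$ in $x$ at the scale $T^{3/4}$, and points $x_i\in\supp\chi_i$. On $J'\times\supp\chi_i$, the ratio $x/2t$ varies by $O(T^{-1/4})$. By \eqref{hyp}, on this set
\[
\mu(t,x)\le T^{-1}\nu_i(t)+T^{-5/4},\qquad\nu_i(t)=\Big\|e^{-it\Ho}G\Big(\frac12\log t',\frac{x_i}{2t'}\Big)\Big\|_{L^\infty_y}^2 .
\]
The $L^4_tW^{1,4}_y$ Strichartz estimate and the Sobolev embedding give $\int_{J'}\nu_i\lesssim\varepsilon_0^2$. Next, the local mass identity and the bound $\|\partial_xz_1\|\le T^{1/2}M$ yield
\[
\sum_i\Big|\frac d{dt}\int\chi_i|z_1|^2\Big|\lesssim T^{-1/4}M^2+M\|F\| .
\]
Hence $\sum_i\sup_{J'}\int\chi_i|z_1|^2\lesssim M^2+M\|F\|_{L^1(J';L^2)}$, and
\[
\int_{J'}\|U_az_1\|^2dt\lesssim\varepsilon_0^2T^{-1}\big(M^2+M\|F\|_{L^1(J';L^2)}\big)+T^{-5/4}M^2 .
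\]
Summing over $J'$ proves \eqref{kato}.

\smallskip
\noindent\textbf{Step 3: solving backwards.}
Let $T_*$ be a large dyadic number, and let $U_a+e$ be the local Schwartz solution of \eqref{NLS} with $e(T_*)=0$. We follow it backwards as long as
\begin{equation}\label{boot}
\|e(t)\|_{X^4}\le t^{-3/4}.
\end{equation}
For a word of length at most $n$, the function $z=\Gamma^\alpha e$ satisfies
\[
(i\partial_t-\DD)z=F_1+F_2,\qquad|F_1|\le3|U_a|^2|z|.
\]
By the Leibniz rule and \eqref{Ua}, with $n'=\lfloor n/2\rfloor+2$ and the convention $\|\cdot\|_{X^{-1}}=0$,
\[
\|F_2\|\le\ell(t)\Big(t^{-1}\|e\|_{X^{n-1}}+\big(t^{-1/2}\|e\|_{X^{n'}}+\|e\|_{X^{n'}}^2\big)\|e\|_{X^n}+t^{-2}\Big).
\]
We prove by induction on $n$ that
\begin{equation}\label{decay}
\|e(t)\|_{X^n}\le t^{-1}\ell(t),
\end{equation}
uniformly in $T_*$. We have $n'\le4$ if $n\le4$, and $n'\le n-1$ if $n\ge5$. So \eqref{boot} or the induction hypothesis gives
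\[
\|F_2\|\le\ell(t)\big(t^{-5/4}\|e\|_{X^n}+t^{-2}\big).
\]
On $J=[t,2T]\subset[T,2T]$, with $M=\sup_J\|z\|$, the $L^2$ identity reads
\[
M^2\le\|z(2T)\|^2+6\int_J\|U_az\|^2+2M\|F_2\|_{L^1(J;L^2)} .
\]
We apply \eqref{kato}, with $\Phi\le\ell(T)M+\|F_2\|_{L^1(J;L^2)}$. Choose $\varepsilon_0$ so that $6C_*\varepsilon_0^2\le1/100$, and sum over the words. For $T$ larger than some $T_n$, we obtain
\[
\sup_J\|e\|_{X^n}\le\tfrac32\|e(2T)\|_{X^n}+T^{-1}\ell(T).
\]
As $\frac32<2$, iteration over the dyadic intervals gives \eqref{decay} for $t\ge T_n$. The case $n=4$ improves \eqref{boot} when $t\ge T_0$, for a large $T_0\ge T_4$ independent of $T_*$. The solution therefore exists on $[T_0,T_*]$. For $n\ge5$, Gronwall's lemma extends \eqref{decay} to the remaining interval $[T_0,T_n]$.

Finally let $T_*\to\infty$. Bounded subsets of $\SSS$ are relatively compact, and the equation gives equicontinuity in time. A subsequence thus converges, locally uniformly in time, to a solution satisfying \eqref{decay}. Together with \eqref{Ua}, this proves the proposition.
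\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
Let $g^k=g_{2^k}$ be the solutions given by Theorem~\ref{thm2}. Their Fourier transforms in $y$, denoted by $\tilde g^k$, also solve \eqref{CR}. Choose disjoint intervals $I_k,\tilde I_k\subset(-1,1)$ of length $1/(2k^2)$. Choose cutoffs $0\le\phi_k,\tilde\phi_k\le1$ supported in them, equal to $1$ on their middle halves, and with $m$-th derivatives $O(k^{2m})$. For a large integer $k_0$, define
\[
G(\tau,v)=\sum_{k\ge k_0}\Big(\phi_k(v)\,g^k\big(\phi_k(v)^2\tau\big)+\tilde\phi_k(v)\,\tilde g^k\big(\tilde\phi_k(v)^2\tau\big)\Big).
\]
At most one term is nonzero for a given $v$, so $G(\cdot,v)$ solves \eqref{CR}.

Let us check \eqref{hyp}. Every norm $\|g^k(0)\|_{\HH^\sigma}$ decays faster than any power of $k$. This gives the first condition for large $k_0$. Interpolating between the conserved $L^2$ norm and Lemma~\ref{upper}, we get, for all $m,\sigma$,
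\[
\|g^k(\tau)\|_{\HH^\sigma}\le C_{m,\sigma}k^{-m}\langle\tau\rangle^{\sigma}.
\]
The equation gives similar bounds for all time derivatives of $g^k$, with larger powers of $\langle\tau\rangle$. Each $v$ derivative of $G$ costs a factor $k^2\langle\tau\rangle$ and at most one time derivative. So the second condition in \eqref{hyp} holds, with constants independent of $k_0$.

Let $U$ be the solution given by Proposition~\ref{wave}. As $k_0\to\infty$, the function $U(T_0)$ stays bounded in $\SSS$, while $\|U(T_0)\|=\|G(0)\|\to0$ by conservation of mass. By interpolation $U(T_0)\to0$ in $\SSS$. The local theory then extends $U$ to $[0,T_0]$ for large $k_0$, and shows that $U(0)\to0$ in $\SSS$. We fix $k_0$ so that $U(0)$ lies in the prescribed neighbourhood.

Let $\tau=\frac12\log t$ be large, and choose $k$ with $2^k\le\tau<2^{k+1}$. The Fourier transform commutes with $e^{-it\Ho}$. Restricting $v$ to the middle halves of $I_k$ and $\tilde I_k$, we find
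\begin{align*}
\|\mathcal L_tG(\tau)\|_{L^2_xH^s_y}&\gtrsim k^{-1}\big(\|e^{-it\Ho}g^k(\tau)\|_{H^s}+\|e^{-it\Ho}\tilde g^k(\tau)\|_{H^s}\big)\\
&\gtrsim k^{-1}\|g^k(\tau)\|_{\HH^s}\ge\tau^{\frac s3-1-o(1)} .
\end{align*}
In the other direction, Lemma~\ref{upper} gives $\|\mathcal L_tG(\tau)\|_{L^2_xH^s_y}\lesssim\tau^{s-1}$. The norm $\|\mathcal L_tG(\tau)\|_{H^s_xL^2_y}$ is bounded, because $\partial_x$ acts on $G$ as $iv+\frac1{2t}\partial_v$. Since $U-\mathcal L_tG$ tends to $0$ in $H^s(\R^3)$, the theorem follows. \qed

\section{Transfer to ray coordinates}\label{sec6}

We prove Lemma~\ref{symbol}. Write $V=V_0+V_1$, with $V_0=\vartheta(t)V$. Here $0\le\vartheta\le1$ is smooth, equal to $1$ for $|t|\le1/2$ and supported in $|t|\le1$. Let $\AAA^0$ and $\AAA^1$ be the corresponding parts of \eqref{defA}. Let $\chi(\zeta)$ be a cutoff obeying the derivative bounds \eqref{class} with $m=1$, equal to $1$ on
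\[
\{|k|\le N/2,\ \Lambda^{\eps/2}/2\le N\le2\Lambda\},
\]
and supported in $\{|k|\le N,\ \Lambda^{\eps/2}/3\le N\le3\Lambda\}$. By (b), $b^w=\chi b^w+\negl$. We shall use the formula
\begin{equation}\label{free}
e^{it\Delta}\UU^*F(y)=\frac1{2\pi}\int e^{i(y_1N+y_2k-tE)}(2N)^{-1/2}F(\zeta)\,d\zeta .
\end{equation}

\subsection{Times away from zero}
Since $0\le\AAA^1\le\AAA$, we have $\|\AAA^1u\|\lesssim\|V_1^{1/2}e^{it\Delta}u\|_{L^2_{t,y}}$. Take $u=\UU^*\chi b^wF$ with $\|F\|\le1$, and let $|t|\ge1/2$.

Where $|y|\ge L^2|t|$, formula \eqref{gauss} gives $V\lesssim t^{-2}e^{-cL^4}$, so this region has a negligible contribution. Where $|y|\le L^2|t|$, insert the definition of $b^w$ into \eqref{free}. The derivative of the phase with respect to $E$ is
\[
\frac{y_1}{2N}-t-q_1,
\]
which has size at least $|t|/2$, because $|q_1|\le B/2L$ on $\supp b$. Each integration by parts in $E$ gains a factor $B^C\Lambda^{-\eps}|t|^{-1}$, and the domain of integration has measure $O(\Lambda^C)$. So $e^{it\Delta}u=O((\Lambda|t|)^{-M})$ there, for every $M$. We conclude that $\AAA^1\Op(b)$ is negligible.

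\subsection{The amplitude}
Every Schwartz seminorm of $V_0$ on $\R\times\R^2$ is $O(B^C)$. The kernel of $\AAA^0$ in the variables $\xi,\xi'$ is thus $O(B^{C_M}\langle\xi-\xi'\rangle^{-M})$ for every $M$. By Schur's test, when we compose with $\Op(b)$ we may replace $\AAA^0$ by $\UU^*\chi\,\UU\AAA^0\UU^*\chi\,\UU$.

We compute the kernel of $\UU\AAA^0\UU^*$ from \eqref{free}. The phase is
\[
y_1(N'-N)+y_2(k'-k)-t(E'-E),\qquad\text{where}\quad N'-N=\frac{(E'-E)-(k'+k)(k'-k)}{N+N'} .
\]
It equals $q\cdot(\zeta'-\zeta)$, with $q_1=-t+y_1/(N+N')$ and $q_2=y_2-y_1(k+k')/(N+N')$. Hence the kernel is exactly
\[
\frac1{(2\pi)^2}\int e^{iq\cdot(\zeta'-\zeta)}\mathsf A(q,\zeta,\zeta')\,dq,
\]
with the amplitude
\[
\mathsf A=\frac1{2\sqrt{NN'}}\int_\R V_0\Big(\frac r{N+N'}-q_1,\ r,\ q_2+r\,\frac{k+k'}{N+N'}\Big)\,dr .
\]
All derivatives of $\chi(\zeta)\chi(\zeta')\mathsf A$ are $O(B^C)$, with a gain of $\Lambda^{-\eps/2}$ for each derivative in $\zeta$ or $\zeta'$. The standard reduction of an amplitude to a Weyl symbol \cite[Chapter 4]{Zw} therefore applies. Modulo negligible operators, the Weyl symbol is an asymptotic series. Its $l$-th term is a linear combination of the functions
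\[
\partial_q^\alpha(\partial_\zeta-\partial_{\zeta'})^\alpha(\chi\chi'\mathsf A)\big|_{\zeta'=\zeta},\qquad|\alpha|=l,
\]
where $\chi'=\chi(\zeta')$. It is real, as the operator is self-adjoint. We define $\sfa$ as the sum of this series, multiplied by a cutoff in $S(1)$ which equals $1$ on $\RR_2$. The first assertion of Lemma~\ref{symbol} will follow from (c), once we know that $\sfa\in S(m_0)$.

\subsection{The symbol in the corridor}
On $\RR_1$ we have $\chi=1$, and the leading term is
\[
a_0=\frac1{2N}\int_\R V_0\Big(\frac r{2N}-q_1,\ r,\ q_2+r\theta\Big)\,dr .
\]
In the contribution of $\varphi_j$, put $r=\alpha_jL_j+r'$. The range $|r'|\ge B^2$ contributes $O(e^{-cB^4})$, and so do its derivatives. This is negligible compared with $m_0\ge\Lambda^{-2}$.

For $|r'|\le B^2$, the time $t=r/2N-q_1$ is $O(B/L)$, so $\vartheta(t)=1$. The second coordinate of $y-X_j(t)$ is
\[
q_2+r\theta-\beta_jB-2t\gamma_jL_j=-\beta_j(B-e_j\cdot p)+\Delta_j,\qquad e_j=\beta_j(1,\alpha_j,\gamma_j),
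\]
where
\[
\Delta_j=\Big(\frac{L_j}L-1\Big)(\alpha_jp_2+\gamma_jp_3)+r'\theta-\frac{\gamma_jL_jr}N .
\]
The vectors $e_j$ run through $\{\pm1\}^3$. With $Z=\{\cdot,f\}$ as in Lemma~\ref{escape}, both $\Delta_j$ and $Z\Delta_j$ are $O(B^{-4})$, and $Zp=O(B)$. By \eqref{gauss} and \eqref{defA}, the $j$-th integrand is therefore
\[
\frac4{\pi^2}\exp\big(-r'^2-(B-e_j\cdot p)^2+\varrho_j\big),\qquad|\varrho_j|+|Z\varrho_j|\lesssim B^{-3}.
\]
We integrate in $r'$ and sum over $j$. Since $Z\big((B-e_j\cdot p)^2\big)=O(B^2)$, we obtain
\[
a_0=c_0m_0+O(B^{-3}m_0),\qquad Za_0=c_0Zm_0+O(B^{-1}m_0).
\]

Finally, a derivative of $\mathsf A$ on the diagonal multiplies the integrand, for $|r'|\le B^2$, by a factor $O(B^C)$. It also gains $N^{-2}$ for each derivative in $E$ or $E'$, and $N^{-1}$ for each derivative in $k$ or $k'$. The $l$-th term of the series thus satisfies \eqref{class} with $m=m_0N^{-l}$. This proves that $\sfa\in S(m_0)$. The vector field $Z$ preserves the bounds \eqref{class}, so on $\RR_2$ both $\sfa-a_0$ and $Z(\sfa-a_0)$ are $O(B^C\Lambda^{-\eps/2}m_0)$. Lemma~\ref{symbol} is proved. \qed

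\end{document}
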